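\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\alb}{\operatorname{alb}}
\newcommand{\hX}{\widehat X}
\newcommand{\hZ}{\widehat Z}

\begin{document}

\title[Rigidity of cohomologically hyperbolic endomorphisms]
{Rigidity of cohomologically hyperbolic \'etale endomorphisms of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

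\begin{abstract}
We prove that an \'etale endomorphism of a compact K\"ahler manifold of dimension at least three comes from an affine map of a complex torus as soon as its first dynamical degree exceeds the second. We deduce a complete classification of the cohomologically hyperbolic \'etale endomorphisms of K\"ahler threefolds, and we solve the problem of Dinh and Sibony on abelian automorphism groups of maximal rank.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$ throughout.

Let $f$ be a surjective endomorphism of a compact K\"ahler manifold $X$ of dimension $n$. Its $k$-th dynamical degree $d_k(f)$ is the spectral radius of $f^*$ on $H^{k,k}(X,\R)$. The sequence $d_0=1,d_1,\dots,d_n=\deg f$ is log-concave. Following Guedj \cite{Gu}, $f$ is called {\it cohomologically hyperbolic} if one degree $d_\ell(f)$, the {\it dominant} one, is strictly larger than all the others.

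D.-Q. Zhang \cite[Theorem 1.2]{Zh1} showed that this forces $\kappa(X)\le 0$. Dinh, Nguy\^en and Truong \cite{DN,DNT} extended that result to meromorphic maps. The main result of Zhang's paper, \cite[Theorem 1.1]{Zh1}, sorts the projective threefolds with a cohomologically hyperbolic \'etale endomorphism into five classes. Up to birational equivalence they are $Q$-tori, weak Calabi--Yau varieties, rationally connected varieties, smooth families of rational surfaces over an elliptic curve, and \'etale quotients of (elliptic curve)$\,\times\,$(K3). In the second and third classes $f$ is an automorphism, and it is left undetermined. Oguiso and Truong \cite{OT} gave examples in both classes, built from tori; see \cite{Le} for constraints on other constructions. We show that every example is built from a torus, and that this is a phenomenon in all dimensions $n\ge3$.

We say that $f$ is {\it Kummer} if there are a complex torus $T$, a finite group $G$ acting on $T$ freely outside a finite set, a bimeromorphic morphism $X\to T/G$, and an affine endomorphism of $T$ which induces the same map on $T/G$ as $f$ does. A more precise form of the following result is Theorem \ref{detailed}.

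\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge3$, and let $f$ be an \'etale endomorphism of $X$ with $d_1(f)>d_2(f)$. Then $f$ is Kummer. If $\deg f\ge2$, then $X$ itself is a $Q$-torus.
\end{theorem}

Passing to $f^{-1}$, we see that an automorphism with dominant degree $d_{n-1}$ is also Kummer when $n \ge 3$. This range is optimal. For $1\le\ell\le n-1$, all automorphisms in dimension $n$ with dominant degree $d_\ell$ are Kummer {\it if and only if} $n\ge3$ and $\ell\in\{1,n-1\}$; see Example \ref{sharp}. One may compare Theorem \ref{main} with the Franks--Newhouse theorem on Anosov diffeomorphisms of codimension one \cite{Ne} and with the work of Ghys \cite{Gh}. Our hypothesis, however, concerns only the action on cohomology.

In dimension three, the five classes reduce to two, each given by an explicit construction. Projectivity is not needed.

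\begin{theorem}\label{three}
Let $f$ be a cohomologically hyperbolic \'etale endomorphism of a compact K\"ahler threefold $X$. Then one of the following holds.
\begin{itemize}
\item[(1)] $f$ is Kummer, and $G$ acts freely on $T$ if $\deg f\ge2$.
\item[(2)] $\deg f\ge2$, and $f$ lifts to a product map $f_E\times f_S$ on a finite \'etale cover $E\times S$ of $X$. Here $f_E$ is an isogeny of an elliptic curve $E$, the surface $S$ is rational or bimeromorphic to a K3 surface, and $f_S\in\Aut(S)$ has positive entropy.
\end{itemize}
In particular, every automorphism of a compact K\"ahler threefold with $d_1\ne d_2$ is Kummer.
\end{theorem}

Dinh and Sibony \cite{DS} proved that an abelian group of automorphisms whose non-trivial elements have positive entropy has rank at most $n-1$. They asked for a description of the case of equality. Zhang \cite{Zh2} treated projective varieties which are not rationally connected, and Zhong \cite{Zo} treated K\"ahler threefolds under the same restriction. To our knowledge the rationally connected case was open even for $n=3$.

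\begin{theorem}\label{rank}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge3$. Let $\Gamma\cong\Z^{n-1}$ be a subgroup of $\Aut(X)$ whose non-trivial elements have positive entropy. Then all elements of $\Gamma$ are Kummer, with respect to one and the same morphism $X\to T/G$.
\end{theorem}

We also extend \cite[Theorem 1.3]{Zh1} on fundamental groups.

\begin{corollary}\label{top}
In Theorem \ref{main}, $\pi_1(X)$ is finite or virtually $\Z^{2n}$. In Theorem \ref{three}, it is finite, virtually $\Z^2$ or virtually $\Z^6$.
\end{corollary}

Recognizing a torus quotient by the vanishing of Chern numbers against a nef and big class is the strategy of Cantat--Zeghib \cite{CZ} and Zhang \cite{Zh2}, who obtain that class from a large group. Two steps are new here. We construct the class from a single map (Lemmas \ref{current} and \ref{null}). We then show that the resulting contraction is a torus quotient even when $X$ is rationally connected (Lemma \ref{key}). Lemma \ref{big} is a K\"ahler variant of a special case of Xie's theorem on the spectrum of the big cone \cite{Xi}. Lemma \ref{density} is a uniform version of a known recurrence property of Noetherian spaces; cf.\ \cite{BGT}. We do not use the recently announced proofs of the abundance and abelianity conjectures \cite{OA}. Ramified endomorphisms are not treated in this paper.

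\begin{convention}
\begin{itemize}
\item[(1)] Endomorphisms are surjective. Subvarieties are closed, analytic and irreducible. A subvariety $V$ is {\it preperiodic} if some $f^m(V)$ is periodic.
\item[(2)] A $Q$-{\it torus} is a finite \'etale quotient of a complex torus.
\item[(3)] The words nef, pseudo-effective and big refer to classes in $H^{1,1}(X,\R)$. A class is big if it contains a K\"ahler current. The Lelong number of a current $S$ at $x$ is $\nu(S,x)$.
\end{itemize}
\end{convention}

\section{Proofs of Theorems \ref{main} - \ref{rank}}

Most of this section is devoted to the following result, which implies Theorem \ref{main}.

\begin{theorem}\label{detailed}
Let $X$ and $f$ be as in Theorem \ref{main}. Let $Z$ be the union of the preperiodic subvarieties $V$ with $0<\dim V<n$. Then $Z$ is a proper closed analytic subset, and it is empty if $\deg f\ge2$. There is a bimeromorphic morphism $\pi\colon X\to T/G$ onto a finite quotient of a complex torus with the following properties.
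\begin{itemize}
\item[(1)] The set $\pi(Z)$ is finite. Over its complement, $\pi$ is an isomorphism and $T\to T/G$ is \'etale.
\item[(2)] The map $f$, and every automorphism of $X$ preserving $Z$, descends to $T/G$ and lifts to an affine map of $T$.
\end{itemize}
\end{theorem}

\begin{remark}
If $X$ is a simply connected Calabi--Yau threefold, then $\pi$ is a birational $c_2$-contraction in the sense of \cite{OS}. By the classification given there, $X$ is one of two rigid threefolds, the crepant resolutions of quotients of abelian threefolds by groups of order $3$ and $7$.
\end{remark}

\begin{setup}{\bf Results that we quote.}
Here $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$.
\begin{itemize}
\item[(F1)] \cite{DNT} Let $\phi\colon X\dashrightarrow B$ be a dominant meromorphic map to a compact K\"ahler manifold, with $\phi\circ f=g\circ\phi$. Then $d_k(f)=\max_j d_j(g)\,d_{k-j}(f|\phi)$. The relative degrees $d_i(f|\phi)$ are defined for $0\le i\le n-\dim B$. They are at least $1$, and $d_0(f|\phi)=1$.
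\item[(F2)] \cite{Po} If $\alpha,\beta$ are nef and $\alpha^n>n\,\alpha^{n-1}\cdot\beta$, then $\alpha-\beta$ is big.
\item[(F3)] \cite{De} There is a constant $A_0$ with the following property. Let $S\ge\theta$ be a closed $(1,1)$-current, with $\theta$ a smooth real form, and let $c>0$. Then the class of $S$ contains a closed current $\ge\theta-A_0c\,\omega$ which is smooth outside $\{\nu(S,\cdot)\ge c\}$. The constant depends only on a curvature bound for $T_X$. So the same $A_0$ serves for $f^{m*}\omega$ when $f$ is \'etale. Also, every K\"ahler current is cohomologous to one with analytic singularities and no larger Lelong numbers.
\item[(F4)] If $X$ is not uniruled, then $K_X$ is pseudo-effective. See \cite{BDPP} for projective $X$, \cite{Br} for $n=3$, and \cite{Ou} in general.
\item[(F5)] Let $Y$ be a normal compact K\"ahler space of dimension $n\ge3$ with $K_Y\sim_\Q0$. Let $X\to Y$ be a resolution which is an isomorphism outside a finite subset of $Y$. Let $\xi$ be the pullback of a K\"ahler class of $Y$, and assume $c_2(X)\cdot\xi^{n-2}=0$. (This number does not depend on the resolution; see \cite[\S2]{CGG}.)
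\begin{itemize}
\item[(a)] \cite[Theorem A]{CGG} If $Y$ is klt, then $Y$ is the quotient of a complex torus by a finite group acting freely in codimension two.
\item[(b)] \cite{Ch} If the tangent sheaf of $Y$ is stable with respect to $\xi$, then $T_{Y_{\rm reg}}$ has a projectively flat Hermitian metric. This is the equality case of the Bogomolov--Gieseker inequality on $Y$.
\end{itemize}
\item[(F6)] \cite{Fl} On a normal variety of dimension $n$ with isolated singularities, a holomorphic $p$-form on the smooth locus extends to every resolution if $p\le n-2$.
\end{itemize}
\end{setup}

\begin{setup}{\bf Proof of Theorem \ref{detailed}.}
Put $e=\deg f$ and $\lambda=d_1(f)$. By log-concavity, $d_k(f)<\lambda$ for all $k\ge2$. Fix a K\"ahler form $\omega$ and write $\omega_m=f^{m*}\omega$; the same letters denote the classes. The map $f^*$ is invertible on cohomology, with inverse $f_*/e$. Both $f^*$ and $f_*$ preserve the K\"ahler and pseudo-effective cones.

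By the Perron--Frobenius theorem there is a nef class $L\ne0$ with $f^*L=\lambda L$. Set
$$V^-=\{\beta\in H^{1,1}(X,\R) \mid f^{m*}\beta\to0 \text{ as } m\to+\infty\}.$$
A cohomology class is {\it neutral} if it lies in the sum of the generalized eigenspaces of $f^*$ for the eigenvalues of modulus one. Since $f$ is \'etale, the Chern classes of $X$ and their products are neutral.
\end{setup}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(1)] $L\cdot f^{m*}\alpha\to0$ for every $\alpha\in H^{1,1}(X,\R)$. In particular $L^2=0$.
\item[(2)] Let $c\in H^{k,k}(X,\R)$ be neutral, with $1\le k\le n-1$. Then $c\cdot L=0$, and $c\cdot\xi^{n-k}=0$ for all $\xi\in\R L+V^-$.
\item[(3)] $f$ preserves no meromorphic fibration over a base $B$ with $0<\dim B<n$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We have $L\cdot f^{m*}\alpha=\lambda^{-m}f^{m*}(L\cdot\alpha)$, and $d_2(f)<\lambda$.

(2) The class $c\cdot L$ involves only eigenvalues of modulus $\lambda>d_{k+1}(f)$, so it vanishes. For $\beta\in V^-$ we have $e^m\,c\cdot\beta^{n-k}=f^{m*}c\cdot(f^{m*}\beta)^{n-k}$. This tends to $0$, because the first factor grows at most polynomially and the second decays exponentially.

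(3) This is the criterion of \cite{OT}. Such a fibration $\phi$ would give $d_2(f)\ge d_1(g)\,d_1(f|\phi)\ge d_1(f)$ by (F1).
\end{proof}

\begin{lemma}\label{big}
The affine space $L+V^-$ contains a big class.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(1) we can fix $m$ with
$$(n-1)\,L\cdot(\omega/2)^{n-2}\cdot\omega_m<L\cdot(\omega/2)^{n-1}.$$
Since $L^2=0$, (F2) shows that $\omega/2+tL-\omega_m$ is big for $t\gg0$.

Suppose that $\R L+V^-$ misses the big cone. Then there is a linear form $\gamma\ne0$ which vanishes on $\R L+V^-$ and is non-negative on pseudo-effective classes. The forms $\gamma\circ f^{j*}$ have the same properties, so $\gamma(\omega_{j+m})\le\gamma(\omega_j)/2$ for all $j\ge0$. As $\omega$ is interior to the pseudo-effective cone, $\gamma\circ f^{j*}\to0$. This is impossible, because all eigenvalues of $f^*$ on $H^{1,1}(X,\R)/V^-$ have modulus at least $1$.

Thus some $xL+\beta$ with $\beta\in V^-$ is big. Increase $x$ until it is positive, and rescale.
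\end{proof}

Fix a big class $L+\beta$ with $\beta\in V^-$. Fix in it a K\"ahler current $S\ge\varepsilon\omega$ with analytic singularities along a proper analytic subset $B$.

\begin{lemma}\label{preperiodic}
$Z$ is a closed analytic subset of $B$, and $f^{-1}(Z)=Z$.
\end{lemma}

\begin{proof}
Let $V$ be preperiodic of dimension $p$, with $0<p<n$. Choose $r$ such that $V_0=f^r(V)$ satisfies $f^r(V_0)=V_0$. Since $f_*$ is injective on cohomology, $[V]$ is proportional to $[V_0]$. Hence $f^r_*[V]=e_0[V]$, where $e_0=\deg(f^r|V_0)$ lies in $[1,e^r]$. So $[V]$ is an eigenvector of $f^{r*}$ with eigenvalue $e^r/e_0\ge1$. As in Lemma \ref{basic}(2), we get $L\cdot[V]=0$.

Suppose $V\not\subset B$. Restricting $S$ to $V$ gives $(\beta-\varepsilon\omega)\cdot\alpha^{p-1}\cdot[V]\ge0$ for every K\"ahler class $\alpha$. Take $\alpha=(f^{rm*})^{-1}\omega$ and apply $f^{rm*}$ to all the factors. This gives
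$$\varepsilon\,\omega_{rm}\cdot\omega^{p-1}\cdot[V]\ \le\ f^{rm*}\beta\cdot\omega^{p-1}\cdot[V]\ \longrightarrow\ 0.$$
But $\omega_{rm}^p\cdot[V]=e_0^m\,\omega^p\cdot[V]$. So the left side is at least $\varepsilon\,\omega^p\cdot[V]>0$, by the Khovanskii--Teissier inequality. This contradiction shows that $Z\subset B$.

Clearly $f^{-1}(Z)=Z$. Since $f$ is finite and \'etale, the Zariski closure $\overline Z\subset B$ also satisfies $f^{-1}(\overline Z)=\overline Z$. Its components have positive dimension and are permuted by $f$. Hence $\overline Z=Z$.
\end{proof}

\begin{lemma}\label{density}
Let $B'\subsetneq X$ be a closed analytic subset and let $\delta>0$. There are a constant $C$ and a finite union $P$ of periodic proper subvarieties with the following property. For all $N$, if $x,f(x),\dots,f^{N-1}(x)$ avoid $P$, then at most $\delta N+C$ of these $N$ terms lie in $B'$.
\end{lemma}

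\begin{proof}
We use induction on $\dim B'$. Dividing $\delta$ among the components, we may assume that $B'$ is irreducible. If $B'$ is periodic, take $P=B'$. Otherwise fix $r>2/\delta$. The set $B''=\bigcup_{j=1}^rB'\cap f^{-j}(B')$ has smaller dimension than $B'$. Two visits of an orbit to $B'\setminus B''$ are more than $r$ steps apart. Now apply the induction hypothesis to $B''$ and $\delta/2$.
\end{proof}

\begin{lemma}\label{current}
Some class $\xi\in L+V^-$ contains a K\"ahler current with analytic singularities which is smooth outside $Z$.
\end{lemma}

\begin{proof}
Let $\nu_0>0$ bound the Lelong numbers of $S$. Choose $\delta>0$ with $2A_0\delta\nu_0<\varepsilon$. Let $P$ and $C$ be given by Lemma \ref{density} for $B$ and $\delta$, and fix $N>C/\delta$. The set $P_N=\bigcup_{k<N}f^{-k}(P)$ lies in the union of $Z$ and a finite set. Put
$$S_N=\sum_{k=0}^{N-1}f^{k*}S,\qquad \Omega=\sum_{k=0}^{N-1}\omega_k,\qquad c=2\delta N\nu_0.$$
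Then $S_N\ge\varepsilon\Omega$. For $x\notin P_N$ we have $\nu(S_N,x)=\sum_k\nu(S,f^k(x))<c$.

For each $k<N$, apply (F3) with the K\"ahler form $\omega_k$. We obtain a current cohomologous to $S_N$, smooth outside $P_N$, and bounded below by $\varepsilon\Omega-A_0c\,\omega_k$. The average of these $N$ currents is bounded below by $(\varepsilon-2A_0\delta\nu_0)\Omega$. So it is a K\"ahler current, smooth outside $P_N$.

By (F3) we may replace it by one with analytic singularities contained in $P_N$. Its finitely many poles outside $Z$ are removed by taking regularized maxima with smooth strictly plurisubharmonic local functions. Finally, the class of $S_N$ is a positive multiple of a class in $L+V^-$.
\end{proof}

Canonical resolution commutes with \'etale maps. So after an $f$-equivariant blowup over $Z$, we may assume that $Z=\bigcup D_i$ is a simple normal crossing divisor, possibly empty. The conclusion of Lemma \ref{current} persists for the pullback of $\xi$. A contraction of the new $Z$ to points factors through the original manifold, so this replacement is harmless.

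Write $U=X\setminus Z$ and $\xi=L+M$, with $M\in V^-$. Resolving the singularities of the current, we get a modification $\tau\colon\hX\to X$, isomorphic over $U$, such that
\begin{equation}\label{AE}
\tau^*\xi=A+E .
\end{equation}
Here $A$ is a K\"ahler class, and $E$ is an effective divisor supported on the simple normal crossing divisor $\hZ=\tau^{-1}(Z)=\bigcup\hZ_i$. Since the K\"ahler cone is open, we may assume that every $\hZ_i$ has a positive rational coefficient in $E$.

\begin{lemma}\label{null}
If $Z\ne\emptyset$, then $f$ is an automorphism, and all classes in $\R L+V^-$ restrict to zero on every $D_i$.
\end{lemma}

\begin{proof}
Choose $r$ with $f^{-r}(D_i)=D_i$ for all $i$. The classes $[D_i]$ are then fixed by $f^{r*}$. Fix a component $D=D_j$ and put $g=f^r|D$. By Lemma \ref{basic}(2), $L\cdot[D]=0$. So the nef class $L|_D$ vanishes.

The direct image under $\tau$ of a K\"ahler form in $A$ is a K\"ahler current on $X$, smooth outside a set of codimension two. It therefore restricts to $D$. Thus
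$$(\xi-\tau_*E)|_D=(M-\tau_*E)|_D$$
is big. Its forward orbit under $g^*$ is bounded. Hence so is the forward orbit of a K\"ahler class of $D$, and $d_1(g)=1$.

By log-concavity all dynamical degrees of $g$ equal $1$. In particular $e^r=\deg g=1$. Also $d_1(g^{-1})=d_{n-2}(g)=1$. So $g^*$ has no eigenvalue of modulus less than $1$ on $H^{1,1}(D,\R)$, and $V^-$ restricts to zero.
\end{proof}

On $\hZ_i$ we now have $-E\equiv A$. So $-E$ is ample on $\hZ$. By Grauert's criterion \cite{Gr}, the connected components of $\hZ$ can be contracted to points of a normal compact complex space $Y$, and $-E$ is ample over $Y$. The contraction factors through $X$. We write $\pi$ for both maps $\hX\to Y$ and $X\to Y$, and we regard $U$ as the complement of a finite set in $Y$. If $Z=\emptyset$, then $Y=X$.

Call a finite \'etale cover of $U$ {\it admissible} if it corresponds to a subgroup of $\pi_1(U)$ which every endomorphism of $\pi_1(U)$ maps into itself. Such a cover is Galois, and $f$ lifts to it. Every finite \'etale cover is dominated by an admissible one. Indeed, $\pi_1(U)$ is finitely generated, so we may intersect all its subgroups of index at most $m$. It now suffices to prove:
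\begin{itemize}
\item[$(*)$] there is a finite surjective morphism from a complex torus to $Y$ which is \'etale over $U$.
\end{itemize}
For then we may replace the torus by an isogenous torus $T$ such that the cover is admissible. We get $Y=T/G$. The maps in Theorem \ref{detailed}(2) lift to the complement of a finite set in $T$, and hence to affine maps of $T$.

Suppose first that $Z=\emptyset$. Then $\xi$ is a K\"ahler class. By Lemma \ref{basic}(2),
\begin{equation}\label{chern}
c_1(X)\cdot\xi^{n-1}=c_1(X)^2\cdot\xi^{n-2}=c_2(X)\cdot\xi^{n-2}=0 .
\end{equation}
The Hodge index theorem gives $c_1(X)=0$. By Yau's theorem $X$ is a $Q$-torus, and $(*)$ holds.

{\it From now on $Z\ne\emptyset$, so $f$ is an automorphism.} The equalities \eqref{chern} still hold. We omit $\tau^*$ from the notation. Since $\xi\cdot[\hZ_i]=0$, \eqref{AE} gives
\begin{equation}\label{power}
\xi^k=\xi\cdot A^{k-1}\qquad(k\ge1).
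\end{equation}

\begin{lemma}\label{hodge}
\begin{itemize}
\item[(1)] $\xi$ and $M$ are nef.
\item[(2)] Every neutral class $y\in H^{1,1}(X,\R)$ is a linear combination of the $[D_i]$.
\item[(3)] $K_U$ is a torsion line bundle, that is, $K_Y\sim_\Q0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $V\subset\hX$ have dimension $p$, and let $1\le k\le p$. By \eqref{power}, $\xi^k\cdot A^{p-k}\cdot[V]=(A+E)\cdot A^{p-1}\cdot[V]$. This is zero if $V\subset\hZ$ and positive otherwise. So $\xi$ is nef by the Demailly--P\u aun criterion \cite{DP}, and $\xi^n>0$.

Since $L^2=0$ and $M^n=0$, we have $\xi^n=n\,\xi^{n-1}\cdot L$. By (F2), $\xi-sL$ is big for $0\le s<1$. Hence $M$ is pseudo-effective. Choose positive currents in the classes $f^{m*}M$. Their masses tend to zero, so their Lelong numbers tend to zero uniformly. Their direct images under $f^m$ lie in $M$ and have the same Lelong numbers. By (F3), $M$ is nef.

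(2) On $H^{1,1}(\hX,\R)$ consider the form $q(u,v)=u\cdot v\cdot A^{n-2}$. It is negative definite on $\xi^\perp$, since $q(\xi,\xi)>0$. By Lemma \ref{basic}(2), $y\cdot\xi^{n-1}=y^2\cdot\xi^{n-2}=0$. So $y$ and all the $[\hZ_i]$ lie in $\xi^\perp$. Choose $y'=y-\sum c_i[\hZ_i]$ orthogonal to all the $[\hZ_i]$. The Hodge index theorem on $\hZ_i$ gives $y'^2\cdot A^{n-3}\cdot[\hZ_i]\le0$. Therefore
$$q(y',y')=y'^2\cdot(\xi-E)\cdot A^{n-3}=y^2\cdot\xi^{n-2}-y'^2\cdot E\cdot A^{n-3}\ge0 .$$
Thus $y'=0$, and we push forward to $X$.

(3) By (2), there are integers $m>0$ and $k_i$ such that $mK_X-\sum k_iD_i$ lies in $\Pic^0(X)$. This point is fixed by an iterate $f^r$. If it is not torsion, then $f^{r*}$ fixes a holomorphic $1$-form $\sigma\ne0$. The class $\eta$ of $\sqrt{-1}\,\sigma\wedge\bar\sigma$ is then nef, non-zero and neutral. But $\eta\cdot\xi^{n-1}=\eta\cdot(A+E)\cdot A^{n-2}>0$, contradicting Lemma \ref{basic}(2).
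\end{proof}

Let $\mathcal C$ be the cone of nef classes in $V^-$. We add to $M$, and to $A$, a class from the relative interior of $\mathcal C$. This preserves everything above. So we may assume that {\it $M$ lies in the relative interior of $\mathcal C$}.

\begin{lemma}\label{kahler}
Assume $R^1\pi_*\OO_{\hX}=0$. Then $\xi$ is the pullback of the class of a K\"ahler form $\omega_Y$ on $Y$. If moreover $H^2(X,\OO_X)=0$, then $Y$ is projective.
\end{lemma}

\begin{proof}
Let $a$ be a K\"ahler form in $A$, and let $\theta$ be a smooth form in $\xi$. Write $\theta|_{\hZ_i}=dd^cu_i$. The differences $u_i-u_j$ are locally constant on $\hZ_i\cap\hZ_j$. So the forms $d^cu_i$ glue to a primitive of $\theta$ on $\hZ$, and $\xi$ vanishes in $H^2(\hZ,\R)$.

Thus every point of $\pi(\hZ)$ has a Stein neighbourhood whose preimage $W$ satisfies $\xi|_W=0$ and $H^1(W,\OO_W)=0$. Hence $a+[E]=dd^c\varphi$ on $W$. The function $\varphi$ is smooth and strictly plurisubharmonic off $\hZ$, and it tends to $-\infty$ along $\hZ$. Let $\psi$ be a smooth strictly plurisubharmonic function on the neighbourhood in $Y$. Near $\hZ$, replace $\varphi$ by the regularized maximum of $\varphi$ and $\psi-C$, with $C\gg0$. This gives $\omega_Y$.

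Suppose $H^2(X,\OO_X)=0$. The $(1,1)$-classes vanishing on all the $\hZ_i$ then form a rational subspace. Take in it a rational class $H$ so close to $\xi$ that $H-E$ is K\"ahler. The argument above applies to $H$. A multiple of $H$ is the class of a line bundle which is trivial on the sets $W$. It descends to a positive line bundle on $Y$, so $Y$ is projective \cite{Gr}.
\end{proof}

Let $U'\to U$ be an admissible cover. Let $X'$ be a canonical resolution of the normalization of $X$ in $U'$, such that $Z'=X'\setminus U'$ is a simple normal crossing divisor. We call $X'$ an {\it admissible cover} of $X$. It is K\"ahler, and $f$ lifts to an automorphism of $X'$ with the same dynamical degrees.

The pullback of $\xi$ to $X'$ is nef and big, and its null locus is $Z'$. By \cite[Theorem 1.1]{CT} it contains a K\"ahler current with analytic singularities along $Z'$. So everything from \eqref{AE} onwards applies to $X'$. The corresponding space $Y'$ is finite over $Y$. Hence $(*)$ follows from the next two lemmas.

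\begin{lemma}\label{nonuniruled}
If $X$ is not uniruled, then $(*)$ holds.
\end{lemma}

\begin{proof}
Write $K_{\hX}\sim_\Q\sum k_i\hZ_i$, where the $k_i$ are the discrepancies. By (F4) this class contains a positive current. Write that current as $\sum s_i[\hZ_i]+R$, with $s_i\ge0$, where $R\ge0$ has zero generic Lelong number along each $\hZ_i$. Then $R\cdot[\hZ_i]\cdot A^{n-2}\ge0$ by (F3). Hence
$$0=K_{\hX}\cdot\xi\cdot A^{n-2}=R\cdot(A+E)\cdot A^{n-2}\ge R\cdot A^{n-1},$$
and $R=0$. The classes of the exceptional divisors $\hZ_i$ are linearly independent, so $k_i=s_i\ge0$.

Thus $Y$ has canonical, hence rational, singularities. By Lemma \ref{kahler}, \eqref{chern} and (F5a), $Y$ is the quotient of a torus by a finite group acting freely in codimension two. By purity, the quotient map is \'etale over $U$.
\end{proof}

\begin{lemma}\label{key}
Some admissible cover of $X$ is not uniruled.
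\end{lemma}

Suppose that they are all uniruled. The maximal rationally connected fibration is equivariant, so they are all rationally connected by Lemma \ref{basic}(3). In particular they are projective, $\Pic^0=0$, and $H^p(\OO)=H^0(\Omega^p)=0$ for $p>0$. By Lemma \ref{hodge}(3) we may pass to a cover and assume that $K_U$ is trivial. The next three claims lead to a contradiction.

\begin{claim}\label{R1}
$R^1\pi_*\OO_{\hX}=0$. Hence $Y$ is projective and $\xi=\pi^*[\omega_Y]$. The same holds for all admissible covers.
\end{claim}

\begin{proof}
Let $K$ be a canonical divisor of $\hX$ supported on $\hZ$. Take $m$ large and divisible, so that $D=K+mE$ is effective and $R^i\pi_*\OO(-mE)=0$ for $i>0$. Consider the sequence
$$0\to\OO(-mE)\to\OO(K)\to\OO_D(K)\to0 .$$
Grauert--Riemenschneider vanishing gives $R^1\pi_*\OO(K)=0$, so $H^1(D,\OO_D(K))=0$. By Serre duality on $D$, we get $H^{n-2}(D,\OO_D(D))=0$.

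Since $n\ge3$, we have $H^{n-2}(\hX,\OO)=0$. Hence $H^{n-2}(\hX,\OO(D))=0$. Dually, $H^2(\hX,\OO(-mE))=0$. As $H^1(\hX,\OO)=0$, it follows that $H^1(\OO_{mE})=0$. But $R^1\pi_*\OO_{\hX}$ embeds in $H^1(\OO_{mE})$. Now apply Lemma \ref{kahler}.
\end{proof}

For a subsheaf $\mathcal F\subset\Omega^1_X$, put $\deg\mathcal F=c_1(\mathcal F)\cdot\xi^{n-1}$. This is also the degree of the corresponding sheaf on $Y$. By \eqref{chern}, $\deg\Omega^1_X=0$.

\begin{claim}\label{semistable}
Every $\mathcal F\subset\Omega^1_X$ has $\deg\mathcal F\le0$. If equality holds, then $\det\mathcal F|_U$ is torsion.
\end{claim}

\begin{proof}
Curvature decreases in subbundles. So there is a constant $C$ such that $C\omega-c_1(\mathcal F)$ is pseudo-effective for all $\mathcal F\subset\Omega^1_X$. Let $\gamma$ be a product of $n-1$ nef classes. Applying this bound to $f^{m*}\mathcal F$ gives
$$c_1(\mathcal F)\cdot\gamma\ \le\ C\,\omega\cdot f^{m*}\gamma\ =\ C\,\omega_{-m}\cdot\gamma\qquad(m\in\Z).$$
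Let $M_i\in\mathcal C$. If $\gamma=M_1\cdots M_{n-1}$, the right side tends to $0$ as $m\to+\infty$. If $\gamma=L\cdot M_1\cdots M_{n-2}$, it tends to $0$ as $m\to-\infty$, by Lemma \ref{basic}(1). Since $L^2=0$, we conclude that $c_1(\mathcal F)\cdot\gamma\le0$ for every product $\gamma$ of $n-1$ classes in $\R_{\ge0}L+\mathcal C$. In particular $\deg\mathcal F\le0$.

Suppose $\deg\mathcal F=0$, and put $\xi_1=f_*\xi$. By the choice of $M$, the class $t\xi-\xi_1$ lies in $\R_{\ge0}L+\mathcal C$ for $t\gg0$. So $(t\xi)^{n-1}-\xi_1^{n-1}$ is a sum of products as above. Therefore
$$\deg f^*\mathcal F=c_1(\mathcal F)\cdot\xi_1^{n-1}\ge t^{n-1}\deg\mathcal F=0 .$$
Hence all the sheaves $f^{m*}\mathcal F$ with $m\ge0$ have degree zero.

The cotangent sheaf of $Y$ is semistable. By the Jordan--H\"older theorem, the determinants on $U$ of its subsheaves of degree zero fall into finitely many isomorphism classes. Thus $c_1(\mathcal F)$ is periodic modulo the span of the $[D_i]$, so it is neutral. By Lemma \ref{hodge}(2) it is a rational combination of the $[D_i]$. Since $\Pic^0(X)=0$, the claim follows.
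\end{proof}

\begin{claim}\label{stable}
The tangent sheaf of $Y$ is stable.
\end{claim}

\begin{proof}
Otherwise there is $\mathcal F\subset\Omega^1_X$ of degree zero and of rank $r$, with $0<r<n$. By Claim \ref{semistable}, $\det\mathcal F$ becomes trivial on an admissible cover $U'$. So $U'$ carries a non-zero holomorphic $r$-form. If $r\le n-2$, this form extends to $X'$ by (F6). That is impossible, as $X'$ is rationally connected.

So $r=n-1$. Since $K_{U'}$ is trivial, the projective variety $Y'$ has a non-zero vector field. Thus the algebraic group $\Aut^0(Y')$ has positive dimension. It is normalized by the lift of $f$, so the rational quotient of $Y'$ by this group is equivariant. By Lemma \ref{basic}(3) the quotient is a point.

Hence $Y'$ has $n$ generically independent vector fields. Their wedge product is a non-zero section of the trivial sheaf $\OO(-K_{Y'})$, so it has no zero on $U'$. Thus $T_{U'}$ is trivial, and $U'$ carries a non-zero $1$-form. As $1\le n-2$, this again contradicts (F6).
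\end{proof}

We can now finish the proof of Lemma \ref{key}. By \eqref{chern} and (F5b), $T_U$ has a projectively flat Hermitian metric $h$. Multiply $h$ by a function so that a trivializing section of $K_U$ has constant norm. Then $h$ is flat. We shall use two standard facts. The squared norm of a holomorphic section of a Hermitian flat bundle is plurisubharmonic, and it is constant only if the section is parallel. Plurisubharmonic functions extend across a finite subset of the normal space $Y$, and in particular they are bounded above near it.

Apply these facts to the identity map $(T_U,h)\to(T_U,f^*h)$. Its norm is constant, since $Y$ is compact. So $h$ and $f^*h$ have the same Chern connection. Hence $h^{-1}f^*h$ is a holomorphic endomorphism of $T_U$. It extends to the tangent sheaf of $Y$, so it is a scalar by Claim \ref{stable}. Thus $f^*h=c\,h$ for a constant $c>0$.

Next, for every local holomorphic function $z$ on $Y$, the function $|dz|_h^2$ is locally bounded on $Y$. Therefore $\omega_Y\le C\eta$ on $U$ for some $C$, where $\eta$ is the fundamental form of $h$. Since $Y$ is projective, $U$ contains a compact curve $\Delta$. The degrees of curves in $Y$ are bounded below by some $\varepsilon_0>0$. So for all $m\in\Z$,
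$$\varepsilon_0\ \le\ \xi\cdot f^m(\Delta)\ \le\ C\,c^m\int_\Delta\eta .$$
This forces $c=1$. Hence $\xi\cdot f^m(\Delta)$ stays between two positive constants. On the other hand,
$$\xi\cdot f^m(\Delta)=\lambda^m\,L\cdot\Delta+f^{m*}M\cdot\Delta$$
tends to $0$ or to $\infty$ as $m\to+\infty$. This contradiction proves Lemma \ref{key}. Theorems \ref{detailed} and \ref{main} follow. \qed

\begin{setup}{\bf Proof of Theorem \ref{three}.}
If $f$ is an automorphism, then $d_1(f)\ne d_2(f)=d_1(f^{-1})$. Theorem \ref{main} then applies to $f$ or to $f^{-1}$. So assume $\deg f\ge2$. The map $f_*$ embeds $\pi_1(X)$ in itself with index $\deg f$, so $\pi_1(X)$ is infinite. We shall use the following consequence of (F1).
\begin{itemize}
\item[$(\dagger)$] If a map preserves a fibration with positive-dimensional fibres, and all relative degrees equal $1$, then its largest dynamical degree is attained twice.
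\end{itemize}
\end{setup}

\begin{claim}
$\pi_1(X)$ is virtually abelian. The Albanese map of every finite \'etale cover of $X$ is surjective with connected fibres.
\end{claim}

\begin{proof}
If $X$ is not uniruled, then $\kappa(X)\ge0$ by \cite{HP}. So $\kappa(X)=0$ by \cite[Theorem 1.2]{Zh1}. For K\"ahler threefolds with $\kappa=0$, the two assertions are proved in \cite{CC} and \cite[\S5]{Cp} respectively.

If $X$ is uniruled, let $B$ be the base of its maximal rationally connected fibration. Then $\pi_1(B)=\pi_1(X)$, so $B$ is not a point. If $\dim B=2$, the \'etale map $f$ is an isomorphism on the general fibres, which are smooth rational curves. This contradicts $(\dagger)$. So $B$ is a curve whose fundamental group is isomorphic to a proper subgroup of finite index. Thus $B$ is elliptic, and the claim is clear.
\end{proof}

Choose a Galois \'etale cover $X_1\to X$, with group $G$, such that $\pi_1(X_1)\cong\Z^{2q}$ and $f$ lifts to an endomorphism $f_1$. The Albanese map $\alb\colon X_1\to T$ is an isomorphism on $\pi_1$, and $q=\dim T\ge1$. The induced endomorphism $g$ of $T$ therefore has degree $\deg f$. Comparing degrees, we see that for each $m$ the map
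\begin{equation}\label{basechange}
(f_1^m,\alb)\colon X_1\longrightarrow X_1\times_{T,\,g^m}T
\end{equation}
is an isomorphism. So $f_1$ maps fibres of $\alb$ isomorphically onto fibres. By $(\dagger)$, $q\ne2$.

Suppose $q=3$. Then $\alb$ is bimeromorphic, and it induces an equivariant bimeromorphic morphism $X\to T/G$. Let $G_t$ be the stabilizer of a point $t\in T$, and let $W$ be a small invariant ball around $t$. Then $\alb^{-1}(W)/G_t$ is a resolution of $W/G_t$, so it is simply connected by \cite[Theorem 7.8]{Ko}. Since $G_t$ acts freely on $\alb^{-1}(W)$, it is trivial. This is case (1).

Suppose $q=1$, and take a fixed point of $g$ as the origin of $T$. By \eqref{basechange}, translations by $\ker g^m$ lift to deck transformations of $f_1^m$. The union of these deck groups is an infinite torsion group. It acts on $H^2(X_1,\Q)$ through a finite group. By \cite{Li}, a subgroup of finite index lies in $\Aut^0(X_1)$. Hence $\Aut^0(X_1)\to T$ is surjective, and $\alb$ is a fibre bundle.

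The fibre $S=\alb^{-1}(0)$ is simply connected. By $(\dagger)$, the automorphism $f_S=f_1|S$ has positive entropy. So $S$ is rational or bimeromorphic to a K3 surface \cite{Ct}.

We check that $\Aut^0(S)$ is trivial. This is clear in the K3 case, so let $S$ be rational. If the general orbits of $\Aut^0(S)$ were curves, then $f_S$ would preserve a pencil. If there were a dense orbit, then $S$ would have only finitely many negative curves, and an iterate of $f_S$ would descend to a minimal rational surface. In both cases $f_S$ would have zero entropy.

The identity component of the kernel of $\Aut^0(X_1)\to T$ thus acts trivially on $S$. Being normal, it acts trivially on every fibre. The kernel has finitely many components \cite{Li}. So $E=\Aut^0(X_1)$ is an elliptic curve isogenous to $T$, and the action map $E\times S\to X_1$ is finite \'etale. The \'etale map $f_1$ pulls back vector fields to vector fields. Hence $f_1(t\cdot x)=f_E(t)\cdot f_1(x)$ for an isogeny $f_E$ of $E$. So $f$ lifts to $f_E\times f_S$. This is case (2). \qed

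\begin{setup}{\bf Proof of Theorem \ref{rank}.}
By \cite[Theorems 4.3 and 4.7]{DS}, there are nef classes $L_1,\dots,L_n$ with $L_1\cdots L_n>0$ and characters $\chi_i\colon\Gamma\to\R_{>0}$ with $g^*L_i=\chi_i(g)L_i$. Moreover $(\log\chi_1,\dots,\log\chi_{n-1})$ maps $\Gamma$ onto a lattice of $\R^{n-1}$.

If a monomial $\prod L_i^{k_i}$ of degree $n$ is non-zero, then $\prod\chi_i^{k_i}=1$. Since $\prod\chi_i=1$, the lattice property forces all $k_i=1$. Choose $f\in\Gamma$ with $\chi_i(f)<1$ for all $i<n$. Computing the dynamical degrees with the nef and big class $\sum L_i$, we find
$$d_1(f)=\chi_n(f)\ >\ \chi_n(f)\max_{i<n}\chi_i(f)=d_2(f).$$
Every element of $\Gamma$ commutes with $f$, so it preserves the set $Z$ attached to $f$. Now apply Theorem \ref{detailed}. \qed
\end{setup}

\begin{setup}{\bf Proof of Corollary \ref{top}.}
In case (2) of Theorem \ref{three}, $\pi_1(E\times S)=\Z^2$. In the Kummer case, $\pi_1(X)=\pi_1(T/G)$ by \cite[Theorem 7.8]{Ko}. If $G$ acts freely, this group is virtually $\Z^{2n}$.

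Otherwise write $T=\C^n/\Lambda$, and let $\widetilde G$ be the group of all lifts to $\C^n$ of elements of $G$. Then $\pi_1(T/G)$ is the quotient of $\widetilde G$ by the subgroup generated by the elements with fixed points. Some $\sigma\in\widetilde G$ has an isolated fixed point, so its linear part does not have the eigenvalue $1$. The commutators of $\sigma$ with $\Lambda$ then form a subgroup of finite index in $\Lambda$. Hence the quotient is finite. \qed
\end{setup}

\section{Examples}

We show that the cases in our theorems occur and that Theorem \ref{main} is sharp.

\begin{example}\label{tori}
Kummer maps.

Let $K$ be a totally real number field of degree $k\ge2$, and let $E$ be an elliptic curve. A unit $u$ of $K$ acts on $T=E\otimes_\Z\OO_K\cong E^k$, and its eigenvalues are the conjugates of $u$. Fix $1\le j\le k-1$. By Dirichlet's theorem we can choose $u$ with $j$ conjugates outside the unit circle and $k-j$ inside. The dominant degree of $u$ is then $d_j$. A torsion-free subgroup of finite index in $\OO_K^\times$ is an abelian group of maximal rank $k-1$.

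These actions commute with the diagonal action of any subgroup $G\subset\Aut(E,0)$. So they descend to $T/G$ and lift to its canonical resolution. For $k=3$ and $|G|=3$ or $6$, one obtains the Calabi--Yau and rational threefolds of \cite{OT}.
\end{example}

\begin{example}
Case (2) of Theorem \ref{three}.

Let $f_S$ be a surface automorphism with $d_1(f_S)=\mu>1$, and let $f_E$ be an isogeny of degree $e\ge2$. Then $f_E\times f_S$ has degrees $d_1=\max(e,\mu)$, $d_2=e\mu$ and $d_3=e$; cf.\ \cite[\S3]{Zh1}. So every map as in case (2) is cohomologically hyperbolic.
\end{example}

\begin{example}\label{sharp}
Automorphisms which are not Kummer.

Let $S\subset(\mathbb P^1)^3$ be a very general surface of tridegree $(2,2,2)$. It is a K3 surface with transcendental lattice of rank $19$. The product $f_S$ of its three covering involutions has positive entropy.

No complex torus $T$ dominates $S$ meromorphically. Indeed, the pullback of the $2$-form of $S$ would be a constant form of rank two on $T$, whose kernel is tangent to the fibres. The map would then factor through a two-dimensional quotient torus $T'$. This would embed the transcendental lattice of $S$ in $H^2(T',\Q)$, which has dimension $6$.

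So $f_S$ is not Kummer, and Theorem \ref{main} fails for $n=2$. Now let $2\le\ell\le n-2$. Take $u$ as in Example \ref{tori}, with $k=n-2$ and $j=\ell-1$. Then $f_S\times u$ is a cohomologically hyperbolic automorphism of $S\times E^{n-2}$ with dominant degree $d_\ell$. This manifold is not bimeromorphic to any finite quotient of a torus.
\end{example}

\end{document}
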